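\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\vol}{\mathrm{vol}}
\newcommand{\A}{\mathfrak A}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Cor}{Cor}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Subexponential Mixing for $C^2$ Anosov Flows]{Subexponential Mixing for Generic \\ Conservative $C^2$ Anosov Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a generic volume-preserving $C^2$ Anosov flow on a three-manifold is mixing, but not exponentially mixing, even for smooth observables. This disproves the Bowen--Ruelle conjecture in the class $C^2$. The regularity is optimal: for every $r>2$, all mixing volume-preserving $C^r$ Anosov flows in dimension three mix exponentially for every H\"older equilibrium state. Both proofs treat the invariant one-form of the flow as a Weierstrass series with critical parameters. The counterexamples include arbitrarily small time changes of geodesic flows on hyperbolic surfaces.
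\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and results on mixing}
An Anosov flow expands and contracts the directions transverse to its orbits, but is neutral along them. Its rate of mixing therefore depends on cancellation in the flow direction. Bowen and Ruelle \cite{BR} asked whether mixing hyperbolic flows always mix exponentially. For Axiom A flows the answer is no, as shown by suspensions of horseshoes with locally constant return time \cite{Ru,Po}. The remaining assertion is known as the \emph{Bowen--Ruelle conjecture}: a mixing $C^r$ Anosov flow should mix exponentially with respect to the equilibrium states of H\"older potentials, see \cite[\S1]{TZ}.

There are many results in its favour. After the stretched exponential bounds of Chernov \cite{Ch}, Dolgopyat \cite{Do} treated flows with $C^1$ strong foliations that are not jointly integrable. Contact flows were studied by Liverani \cite{Li} and Stoyanov \cite{St}, and flows with a regular strong stable bundle by Butterley and War \cite{BW}. In dimension three, Tsujii \cite{Ts} proved exponential mixing for an open and dense set of volume-preserving $C^r$ Anosov flows, for each $r\geq3$. Tsujii and Zhang \cite{TZ} then proved the conjecture for all $C^\infty$ flows in dimension three, see also their recent work \cite{TZ2} on perturbations of time-one maps. The argument of \cite{TZ} applies in class $C^r$ once $r$ is large in terms of the expansion and contraction rates. To our knowledge, no mixing Anosov flow was known to violate the conjecture.

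We determine how many derivatives are needed for conservative flows in dimension three. Let $M$ be a closed connected three-manifold with a smooth volume form $\vol$ of mass one. Let $\A^r$ be the set of divergence-free $C^r$ vector fields $X$ whose flow $\phi^t$ is Anosov. It is an open subset of a Banach space. For a real observable $A$, put
$$
\Cor_A(t)=\int A\cdot A\circ\phi^t\,d\vol-\Big(\int A\,d\vol\Big)^2 .
$$

Our main result concerns $C^2$, the class in which the ergodic theory of these flows was developed \cite{An,BR}.

\begin{theorem}\label{thm:main}
For every $X$ in a residual subset of $\A^2$, the flow is mixing with respect to $\vol$, and there is $A\in C^\infty(M)$ such that
$$
\limsup_{t\to\infty}\frac1t\ln|\Cor_A(t)|=0 .
$$
\end{theorem}

Thus the generic behaviour in $C^2$ is opposite to that in $C^3$. Any H\"older modulus on the second derivative restores exponential decay.

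\begin{theorem}\label{thm:positive}
Let $r>2$ be real and let $X\in\A^r$ be topologically mixing. Then its flow mixes exponentially, for H\"older observables, with respect to the equilibrium state of every H\"older potential.
\end{theorem}

So for volume-preserving flows in dimension three, the conjecture holds in class $C^r$ if and only if $r>2$.

\subsection{From Anosov flows to critical Weierstrass series}
Our approach has a parallel in the work of Leclerc, Sabri and Sahlsten \cite{LSS} on oscillatory integrals with a Weierstrass phase $W(\theta)=\sum_j\mu^j\varphi(\lambda^j\theta)$. They unfold the relation $W(\theta)=\varphi(\theta)+\mu W(\lambda\theta)$ down to a scale fixed by the frequency, and differentiate the resulting finite sums term by term. Unless a cohomological equation holds, the differentiated sums separate, and twisted transfer operators turn this into decay. They also observe that decay can fail when $\varphi$ is a step function.

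For an Anosov flow the phase is the invariant one-form $\alpha$. On a cross-section with return map $P$ and return time $\tau$, its stable component satisfies
$$
\alpha^s=-(d\tau)^s+P^*\alpha^s .
$$
Each pull-back multiplies frequencies by the unstable expansion and amplitudes by the stable contraction. Conservation of volume makes these factors reciprocal, which is the critical case $\lambda\mu=1$. The differentiated series is then the Birkhoff sum of a single function $g$ of mean zero. Separation of these sums leads to Theorem~\ref{thm:positive}.

At the critical parameter the same mechanism can also be run in reverse. Sums of mean zero can be kept bounded on an invariant Cantor set with arbitrarily small escape rate. On that set, Ces\`aro means of the Weierstrass series show that a $C^2$-small perturbation makes $\tau$ cohomologous to a step function. This places Ruelle's example inside the Anosov flow, and gives the following statement, from which Theorem~\ref{thm:main} follows.

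\begin{theorem}\label{thm:gap}
Let $X\in\A^\infty$ and $N\geq1$. There are $Y\in\A^\infty$, arbitrarily $C^2$-close to $X$, whose correlations satisfy no bound of the form
\begin{equation}\label{e:bound}
|\Cor_A(t)|\leq Ce^{-t/N}\|A\|_{C^N}^2,\qquad t\geq0,\quad A\in C^\infty(M).
\end{equation}
One may instead take $Y=X/\rho$, with invariant measure $\rho\,\vol$, where $\rho$ is smooth and arbitrarily $C^2$-close to $1$.
\end{theorem}

Several ingredients have earlier counterparts. The critical (Zygmund) regularity of $\alpha$ was found by Foulon and Hasselblatt \cite{FH}, following Hurder and Katok \cite{HK}, and $g$ plays the role of their longitudinal KAM cocycle. The variation of $\alpha$ along leaves is what the templates of \cite{Ts,TZ} describe. The main new step is the flattening of the return time, Theorem~\ref{thm:flat}.

\subsection{Implications on time changes}
The second form of Theorem~\ref{thm:gap} gives counterexamples with prescribed orbits.

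\begin{corollary}\label{cor:time}
Let $X\in\A^\infty$, for instance the geodesic vector field of a closed negatively curved surface. For a residual set of positive $\rho\in C^2(M)$, the flow of $X/\rho$ satisfies the conclusions of Theorem~\ref{thm:main} for its invariant volume. Moreover, mixing conservative $C^2$ Anosov flows that are not exponentially mixing exist in every dimension $d\geq5$.
\end{corollary}

\subsection{Prospects for the theory}
We leave three questions open.

\medskip
(a) \emph{The true rate.} Theorem~\ref{thm:main} is compatible with superpolynomial decay for smooth observables, as in \cite{Do,FMT}. Does every mixing $X\in\A^2$ have stretched exponential decay?

\medskip
(b) \emph{Closed orbits.} The construction uses that $g$ has mean zero for the measure under study. Can it be adapted to the measure of maximal entropy, so as to rule out a power saving in the prime orbit theorem?

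\medskip
(c) \emph{Other thresholds.} For dissipative flows, and for most flows in higher dimensions, the Weierstrass series is not critical. We do not determine the threshold there, and our examples do not bear on the conjecture in class $C^\infty$.

\subsection*{Organisation of the paper}
Section~\ref{sec:neg} reduces Theorems~\ref{thm:main} and~\ref{thm:gap} and Corollary~\ref{cor:time} to the flattening theorem, and then proves it. Section~\ref{sec:pos} proves Theorem~\ref{thm:positive} and depends only on \S\,\ref{sec:markov}.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:gap}}\label{sec:neg}

\subsection{Markov sections and autosimilarity}\label{sec:markov}
Let $X\in\A^r$ with $r>2$. The flow is ergodic \cite{An}. We use three classical facts.

First, there is a Markov section \cite{Ra}. It consists of finitely many disjoint closed rectangles $R_a$, each lying in a small smooth transverse disc $D_a$. Here a \emph{rectangle} is a region bounded by two stable and two unstable arcs, that is, traces of weak stable and weak unstable leaves. Let $P$ and $\tau$ be the return map and return time of $R=\bigcup R_a$. An admissible word $w=a_0\dots a_n$, of length $|w|=n$, defines a rectangle $R_w\subset R_{a_0}$ of full stable height, and $P^nR_w$ has full unstable width in $R_{a_n}$. On $R_w$ we always use the corresponding branches of $P$ and $\tau$, which are $C^r$ up to the boundary. The area form $\Omega=\iota_X\vol$ is $P$-invariant and ergodic. It orients the discs, and we write $|E|$ for the area of $E$.

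Second, the stable and unstable line fields $E^s,E^u$ on the discs are $C^{1+\gamma}$ for some $\gamma\in(0,1)$, by the invariant section theorem \cite{HPS}, see also \cite{HK,Ha}.

Third, distortion is bounded. Let $\Lambda_n(x)=\|DP^n|_{E^u(x)}\|$, which grows exponentially. Since area is preserved, for $x\in R_w$ and $n=|w|$ we have
\begin{equation}\label{e:dist}
\Lambda_n(x)^{-1}\asymp\|DP^n|_{E^s(x)}\|\asymp|R_w|,\qquad |R_{ww'}|\asymp|R_w||R_{w'}|.
\end{equation}
The unstable width of $R_w$ and the stable height of $P^nR_w$ are also comparable to $|R_w|$.

Let $\alpha$ be the continuous one-form with $\alpha(X)=1$ that vanishes on the strong stable and strong unstable bundles. It is flow-invariant, so its restriction to the discs satisfies
\begin{equation}\label{e:alpha}
P^*\alpha=\alpha+d\tau .
\end{equation}
Any one-form on the discs splits as $\xi=\xi^s+\xi^u$, with $\xi^s$ vanishing on $E^u$ and $\xi^u$ on $E^s$. This splitting commutes with $P^*$. Iterating \eqref{e:alpha} gives the autosimilarity relation
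\begin{equation}\label{e:auto}
\alpha^s=-\sum_{j=0}^{n-1}(P^j)^*(d\tau)^s+(P^n)^*\alpha^s\qquad\text{on }R_w,\quad n=|w|.
\end{equation}
Define $g$ by
$$
d\big((d\tau)^s\big)=g\,\Omega=-d\big((d\tau)^u\big).
$$
It is H\"older on each $R_{ab}$. Write $S_ng=\sum_{j<n}g\circ P^j$, and let $G(w)$ be the value of $S_{|w|}g$ at a chosen point of $R_w$. Then $S_{|w|}g=G(w)+O(1)$ on $R_w$, and $G(ww')=G(w)+G(w')+O(1)$.

\begin{lemma}\label{lem:curv}
For every word $w$ and every rectangle $Q\subset R_w$,
$$
\oint_{\partial Q}\alpha=-\int_QS_{|w|}g\;\Omega+O(|R_w|).
$$
Consequently $\int_Rg\,\Omega=0$.
\end{lemma}

\begin{proof}
Let $n=|w|$. Integrate \eqref{e:auto} over $\partial Q$ and apply Stokes' formula to the finite sum. The remaining terms are $\oint_{\partial P^nQ}\alpha^s$ and $\oint_{\partial Q}\alpha^u$. They involve only the stable sides of $P^nQ$ and the unstable sides of $Q$, which have length $O(|R_w|)$.

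Now take $Q=R_w$ and sum over all words of length $n$. Interior sides cancel, so $\sum_a\oint_{\partial R_a}\alpha=-n\int_Rg\,\Omega+O(1)$. Let $n\to\infty$.
\end{proof}

\begin{lemma}\label{lem:signs}
Either $G$ is bounded, or there are two periodic itineraries over whose periods the sums of $g$ have opposite signs.
\end{lemma}

\begin{proof}
Suppose that all periodic sums are non-negative, the other case being symmetric. Closing up a word shows that $G\geq-C$. If some $G(w)$ were very large, we could cut a typical orbit at disjoint occurrences of $w$, which have positive frequency. Each occurrence, together with the following gap, would contribute at least $1$ to the Birkhoff sum. This contradicts $\int g\,\Omega=0$.
\end{proof}

\subsection{Slow mixing and flattening}
For the rest of this section $X$ is smooth. We identify the discs with disjoint planar domains on which $\Omega=dx_1\wedge dx_2$.

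\begin{theorem}[Flattening]\label{thm:flat}
Let $\varepsilon>0$. There are compact sets $K\subset K'\subset\inte R$ such that $K$ is totally disconnected, $P(K)=K$, the maps $P$ and $\tau$ are smooth near $K$, and the following hold.
\begin{itemize}
\item[(1)] For every neighbourhood $O$ of $K$ there is $c>0$ such that
$$
|\{x:\ x,Px,\dots,P^nx\in O\}|\geq ce^{-\varepsilon n},\qquad n\geq0.
$$
\item[(2)] For every $\eta>0$ there are smooth functions $f$ and $v$, with $f$ supported in $K'$ and $\|f\|_{C^2}\leq\eta$, such that $\tau-f-v\circ P+v$ is locally constant near $K$.
\end{itemize}
\end{theorem}

We first deduce our results from this theorem. The next lemma realises a change of return time without losing a derivative.

\begin{lemma}\label{lem:real}
Let $D'$ be a small open transverse disc and let $K'\subset D'$ be compact. Let $f$ be smooth and supported in $K'$, with $\int f\,\Omega=0$ and $\|f\|_{C^2}$ small. There is a smooth vector field $Y$, equal to $X$ outside a thin flow box over $D'$, with $\|Y-X\|_{C^2}\lesssim\|f\|_{C^2}$ and the following property. The $Y$-orbit entering the box at $x$ leaves it at the same point as the $X$-orbit, but earlier by $f(x)$. We may take $Y=X/\rho$ with $\int\rho\,d\vol=1$, or take $Y$ divergence-free.
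\end{lemma}

\begin{proof}
We can write $f=\partial_1F_1+\partial_2F_2$, where the $F_i$ are compactly supported in $D'$ and
$$
\|F_i\|_{C^2}+\|\partial_iF_i\|_{C^2}\lesssim\|f\|_{C^2}.
$$
In a coordinate square, take a bump $\zeta$ of integral one, let $\partial_2F_2=\zeta(x_1)\int f\,dx_1$, and integrate the remainder in $x_1$. The general case reduces to this one by a partition of unity, using fixed bumps to transfer mass between overlapping squares.

In the flow box $D'\times[0,t_0]$ we have $X=\partial_t$ and $\vol=dt\wedge\Omega$. Take bumps $\zeta_1,\zeta_2$ of integral one with disjoint supports in $(0,t_0)$, and put
$$
\rho=1-\zeta_1(t)\partial_1F_1-\zeta_2(t)\partial_2F_2,\qquad \Psi(x,t)=\big(x_1-\zeta_1(t)F_1,\ x_2-\zeta_2(t)F_2,\ t\big).
$$
The field $X/\rho$ crosses the box in time $\int\rho\,dt=t_0-f(x)$. The map $\Psi$ is $C^2$-close to the identity and equals it near the boundary of the box. Since $\zeta_1\zeta_2=0$, its Jacobian is $\rho$. Hence
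$$
\Psi_*(X/\rho)=\big(\rho^{-1}(-\zeta_1'F_1,\,-\zeta_2'F_2,\,1)\big)\circ\Psi^{-1}
$$
is divergence-free and has the same exit points and crossing times. The formula gives the $C^2$ bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap} assuming Theorem~\ref{thm:flat}]
Let $\tau_0=\frac12\inf\tau$ and choose $\varepsilon$ with $(4N+3)\varepsilon<\tau_0/N$. Take $K,f,v$ from Theorem~\ref{thm:flat}, with $\eta$ small. Subtracting multiples of fixed bumps supported in $\inte R_a\setminus K$, we may assume that $f$ has integral zero on each $R_a$. Lemma~\ref{lem:real} gives a field $Y$ of either type, with return map $P$ and return time $\tau-f\geq\tau_0$. Let $\psi^t$ be its flow. On a neighbourhood $O$ of $K$, relatively compact in $\inte R$,
$$
\tau-f=v\circ P-v+\ell,
$$
where $\ell$ takes a finite number $q$ of values.

Along orbits staying in $O$, the sum $S_n\ell$ takes at most $(n+1)^q$ values. Hence there is $T=T_n\geq n\tau_0-O(1)$ such that
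$$
Z=\{x:\ x,\dots,P^nx\in O,\ S_n\ell(x)=T\}\qquad\text{satisfies}\qquad|Z|\gtrsim n^{-q}e^{-\varepsilon n}.
$$
The map $\Gamma(x,t)=\psi^{t-v(x)}(x)$ is a local diffeomorphism that pulls the invariant volume back to $dt\wedge\Omega$. For $x\in Z$ we have
\begin{equation}\label{e:sync}
\psi^T\Gamma(x,t)=\Gamma(P^nx,t).
\end{equation}
Choose non-negative $\chi\in C_c^\infty(\inte R)$ and $\zeta\in C_c^\infty(\mathbb R)$, equal to one on $O$ and on $[-1,1]$ respectively. For $\delta\leq1$ let
$$
A(p)=\sum_{\Gamma(x,t)=p}\chi(x)\zeta(t/\delta).
$$
The number of non-zero terms is bounded, so $\|A\|_{C^N}\lesssim\delta^{-N}$ and $\int A\lesssim\delta$. Unfolding the sum and using \eqref{e:sync}, we get $\int A\cdot A\circ\psi^T\geq2\delta|Z|$. If \eqref{e:bound} held, then
$$
n^{-q}e^{-\varepsilon n}\lesssim\delta+\delta^{-2N-1}e^{-n\tau_0/N},
$$
uniformly in $n$ and $\delta$. This is false for $\delta=e^{-2\varepsilon n}$ and $n$ large.
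\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:time}]
Let $\mathcal E_N\subset\A^2$ be the set where \eqref{e:bound} holds with $C=N$. It is closed. Smooth fields are dense in $\A^2$, as one sees by regularising the closed form $\iota_X\vol$. By Theorem~\ref{thm:gap}, $\mathcal E_N$ is nowhere dense.

Suppose that, for some $X$, every smooth $A$ has exponentially decaying correlations. By Baire's theorem, one of the closed sets $\{A:|\Cor_A(t)|\leq je^{-t/j}\text{ for all }t\geq0\}$ has an interior point $A_0$ in $C^\infty(M)$. The identity $2\Cor_A=\Cor_{A_0+A}+\Cor_{A_0-A}-2\Cor_{A_0}$ then shows that $X\in\mathcal E_N$ for some $N$. So the required observable exists for all $X\notin\bigcup_N\mathcal E_N$.

A non-mixing element of $\A^2$ is a suspension with constant return time \cite{An,Pl}, so its periods have rational ratios. On a small open subset of $\A^2$, follow two distinct closed orbits. The set where the ratio of their periods equals a given rational is closed. It has empty interior, since Lemma~\ref{lem:real} changes one period of a smooth field and leaves the other fixed. Thus mixing is also generic.

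The same argument works in the space of positive $C^2$ functions $\rho$, using the time changes in Theorem~\ref{thm:gap} and Lemma~\ref{lem:real}. For $d\geq5$, take such a generic time change of the suspension of a hyperbolic element of $SL(2,\mathbb Z)$. Lift it to the suspension of the product with a hyperbolic element of $SL(d-3,\mathbb Z)$. The lift has two periods with irrational ratio, so it is mixing by the same alternative, and it has the three-dimensional flow as a factor.
\end{proof}

\subsection{Confining the differentiated series}
We now construct $K$. Two points of $K$ are in the same \emph{$\delta$-cluster} if they are joined by a chain of points of $K$ with steps at most $\delta$. Points in different clusters are more than $\delta$ apart.

\begin{lemma}[Confinement]\label{lem:K}
For every $\varepsilon>0$ there is a compact invariant set $K\subset\inte R$, near which $P^{\pm1}$ and $\tau$ are smooth, such that:
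\begin{itemize}
\item[(a)] the sums $S_ng$ are uniformly bounded on $K$;
\item[(b)] every $\delta$-cluster has diameter $O(\delta)$;
\item[(c)] property (1) of Theorem~\ref{thm:flat} holds.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a word $w_*$ of length $2l$ with $P^lR_{w_*}\subset\inte R$. For $B$ large, let $\Sigma_B$ be the closed invariant set of two-sided itineraries in which every block of length $B$ contains $w_*$, and the sum of $g$ over every block is at most $B$ in modulus. Let $K$ be the set of points they code. Then (a) holds.

A point on a stable side of some $R_a$ stays on stable sides under all forward branches. The same holds for unstable sides under backward branches. The occurrences of $w_*$ therefore keep $K$ off $\partial R$. So points of $K$ have unique itineraries, and $P^{\pm1}$ and $\tau$ are smooth near $K$.

Let $x\in K\cap R_w$ and $n=|w|$. The unstable sides of $R_w$ lie in $\partial R$, and $P^n$ maps its stable sides into $\partial R$. Since $\|DP^n\|\lesssim\Lambda_n(x)$ on $R_w$, we get
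\begin{equation}\label{e:inner}
\operatorname{dist}(x,\partial R_w)\gtrsim\Lambda_n(x)^{-1}\asymp|R_w| .
\end{equation}
Thus, for small $\delta$, the $\delta$-cluster of $x$ stays in a rectangle $R_w$ of unstable width $O(\delta)$. Reversing time bounds its stable height. This proves (b).

For (c), fix a small $\varepsilon'>0$. Constants in this paragraph are independent of $\varepsilon'$ and $L$. By Lemma~\ref{lem:curv} and the ergodic theorem, for large $L$ there is a family $\mathcal W$ of words of length $L$, with a common first symbol, such that
$$
|G(w)|\leq\varepsilon'L\quad(w\in\mathcal W),\qquad\sum_{w\in\mathcal W}|R_w|\geq c .
$$
Given $w_1,\dots,w_k\in\mathcal W$, form a word $w_1u_1\cdots w_ku_k$. Here $u_i$ depends only on $w_1,\dots,w_i$. It consists of $w_*$, a power of one of the two periodic words of Lemma~\ref{lem:signs}, and connecting words of bounded length. We choose the sign and the power so that $|G(w_1u_1\cdots w_iu_i)|\leq C$. If $G$ is bounded, no periodic word is needed. Inductively, this is possible with $|u_i|\leq C(\varepsilon'L+1)$.

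On all subwords of such a word, $G$ is bounded in terms of $L$. The same is true after attaching arbitrarily long words of this type on both sides. Hence all these words occur in $\Sigma_B$, once $B$ is large in terms of $L$. For fixed $k$ none is a prefix of another, and by \eqref{e:dist} their rectangles have total area at least $(c'e^{-C'\varepsilon'L})^k$. Take $\varepsilon'$ small and then $L$ large. It follows that the words of length $n$ occurring in $\Sigma_B$ have total area $\gtrsim e^{-\varepsilon n}$.

Finally, given $O$, choose $j$ so that $O$ contains every point whose itinerary agrees on $[-j,j]$ with an element of $\Sigma_B$. Apply the last bound with $n+2j$ and push forward by $P^j$.
\end{proof}

\subsection{Flattening the return time}
From now on $K$ is fixed, and constants may depend on it. For a $C^1$ function or one-form $\xi$ defined near $K$, put
$$
\|\xi\|_K=\sup_K|\xi|+\sup_K|D\xi|+\sup_{x\neq y\in K}\frac{|\xi(x)-\xi(y)|}{|x-y|}.
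$$
For a function $h$ and a form $\xi$ we have
\begin{equation}\label{e:rules}
\|h\xi\|_K\leq\sup_K|h|\,\|\xi\|_K+\|h\|_K\sup_K|\xi|,\qquad\|P^*\xi\|_K\lesssim\|\xi\|_K .
\end{equation}
In this seminorm, a critical Weierstrass sum is controlled by its termwise derivative on $K$ alone.

\begin{lemma}[Critical Weierstrass sums]\label{lem:W}
Let $\xi$ be a $C^{1+\gamma}$ one-form near $K$ that vanishes on $E^u$. Write $d\xi=h\,\Omega$ and $\xi_j=(P^j)^*\xi$. Then $\sum_{j\geq0}\sup_K|\xi_j|<\infty$, and for all $0\leq p\leq q$,
$$
\Big\|\sum_{j=p}^q\xi_j\Big\|_K\leq C_0\max_{p\leq n\leq q}\,\sup_K\Big|\sum_{j=p}^nh\circ P^j\Big|+C(\xi),
$$
where $C_0$ does not depend on $\xi$. The same holds with $E^s$ and $P^{-1}$ in place of $E^u$ and $P$.
\end{lemma}

\begin{proof}
Choose $C^{1+\gamma}$ vector fields $U,V$ spanning $E^u,E^s$ with $\Omega(U,V)=1$, and let $e',e$ be the dual frame. Write $\xi=ae$ and $P^*e=Je$. Then
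$$
\xi_j=a_je,\qquad a_j=(a\circ P^j)\prod_{i<j}J\circ P^i .
$$
Fix $x\in K$ and write $\Lambda_j=\Lambda_j(x)$. By \eqref{e:inner}, for a small $c=c(\xi)$ the ball $B(x,c/\Lambda_j)$ lies in the rectangle of length $j$ containing $x$, and $\xi_j$ is defined on it. On this ball $|a_j|\lesssim\Lambda_j^{-1}$ by \eqref{e:dist}. Also $|Va_j|\lesssim\Lambda_j^{-1}$, because $DP^iV$ decays exponentially. Evaluating $d\xi_j=(h\circ P^j)\Omega$ on $(U,V)$ gives $Ua_j=h\circ P^j+O(\Lambda_j^{-1})$. Since $h$ is H\"older, for $y$ in the ball we obtain
\begin{equation}\label{e:Dxi}
D\xi_j(y)=h(P^jx)\,\Theta(x)+O\big((\Lambda_j|x-y|)^\gamma+\Lambda_j^{-1}\big),\qquad\Theta=e'\otimes e .
\end{equation}
This bounds the first two terms of the seminorm.

Now let $y\in K$ and $\delta=|x-y|>0$. Let $n$ be the first index with $\Lambda_n\delta\geq c$. For $j<n$, integrate \eqref{e:Dxi} along the segment from $x$ to $y$. The main terms give a partial Birkhoff sum times $\Theta(x)(y-x)$, and the errors add up geometrically to $O(\delta)$. For $j\geq n$, use
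$$
|\xi_j(x)|+|\xi_j(y)|\lesssim\Lambda_j(x)^{-1}+\Lambda_j(y)^{-1}.
$$
These terms also add up to $O(\delta)$, since $\Lambda_n(y)\asymp\Lambda_n(x)\geq c/\delta$.
\end{proof}

\begin{lemma}[Approximate cohomological equation]\label{lem:cohom}
For every $\eta>0$ there is a smooth function $v$ with $\|d(\tau-v\circ P+v)\|_K\lesssim\eta$, the implied constant being independent of $\eta$.
\end{lemma}

\begin{proof}
Write $\DD\xi=P^*\xi-\xi$. We solve $d\tau=\DD\omega$ approximately, correct $\omega$ so that it is almost closed on $K$, and then replace it by an exact form.

\emph{Step 1: Ces\`aro means.} For $j\in\mathbb Z$, the form $(P^j)^*\xi-\xi$ is in the range of $\DD$. Hence for each $m$ there is a $C^1$ form $\omega$ near $K$ with
$$
d\tau-\DD\omega=\frac1m\sum_{j=0}^{m-1}\Big((P^j)^*(d\tau)^s+(P^{-j})^*(d\tau)^u\Big).
$$
By Lemmas~\ref{lem:K}(a) and~\ref{lem:W}, the right side has seminorm $O(1/m)$. Fix $m$ so that $\|d\tau-\DD\omega\|_K\leq\eta$. Write $d\omega=k_0\Omega$. Taking the exterior derivative gives $|k_0\circ P-k_0|\lesssim\eta$ on $K$. Choose a smooth $k$ with $|k-k_0|\leq\eta$ on $K$. Then
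\begin{equation}\label{e:k}
\sup_K|k\circ P-k|\lesssim\eta .
\end{equation}

\emph{Step 2: an almost invariant primitive of area.} Let $\eta'\in(0,1)$ satisfy $\eta'\sup_K|k|\leq\eta$. Split $K$ into small clusters and choose a point $x_Q$ in each cluster $Q$. Near $Q$ put $\beta_0=ae$, where $e$ is as above and $a$ is affine with $a(x_Q)=0$ and $Ua(x_Q)=1$. If the clusters are small enough, then $|d\beta_0/\Omega-1|\leq\eta'$ on $K$. Put
$$
\beta=\frac1{m'}\sum_{j=0}^{m'-1}(P^j)^*\beta_0,\qquad\text{so that}\qquad\DD\beta=\frac{(P^{m'})^*\beta_0-\beta_0}{m'} .
$$
We still have $|d\beta/\Omega-1|\leq\eta'$ on $K$. As $m'\to\infty$, Lemma~\ref{lem:W} gives
$$
\|\beta\|_K\leq2C_0+o(1),\qquad\sup_K|\beta|=o(1),\qquad\|\DD\beta\|_K=o(1).
$$
Let $\omega_1=\omega-k\beta$. We have
$$
\DD(k\beta)=(k\circ P-k)\beta+(k\circ P)\DD\beta,\qquad d\omega_1=k_0\Omega-k\,d\beta-dk\wedge\beta .
$$
The function $k$ was fixed before $m'$. So by \eqref{e:rules} and \eqref{e:k}, for large $m'$,
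$$
\|d\tau-\DD\omega_1\|_K\lesssim\eta,\qquad\sup_K|d\omega_1|\lesssim\eta .
$$

\emph{Step 3: integration.} Let $\delta$ be small. On the $\delta/3$-neighbourhood of each $\delta$-cluster $Q$, let $v$ be a quadratic polynomial with $dv(x_Q)=\omega_1(x_Q)$, whose Hessian is the symmetric part of $D\omega_1(x_Q)$. The antisymmetric part is $O(\eta)$. By Lemma~\ref{lem:K}(b), $Q$ lies in a ball of radius $O(\delta)$ about $x_Q$. On this ball, the difference between $\omega_1$ and the differential of the polynomial has derivative $O(\eta)$ and size $O(\eta\delta)$, provided $\delta$ is small enough. Different clusters are $\delta$-separated, so $\|\omega_1-dv\|_K\lesssim\eta$. By \eqref{e:rules}, $\|d\tau-\DD\,dv\|_K\lesssim\eta$. Finally, cut off $v$ away from $K$.
\end{proof}

It remains to pass from $K$ to the whole section. This is a Whitney-type extension, in which we are free to choose a constant on each cluster.

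\begin{lemma}[Extension]\label{lem:ext}
There is a compact $K'\subset\inte R$ with the following property. If $F$ is smooth near $K$ and $\|dF\|_K\leq\eta$, then there is a smooth $f$ supported in $K'$ such that $\|f\|_{C^2}\lesssim\eta$ and $F-f$ is locally constant near $K$.
\end{lemma}

\begin{proof}
Let $\delta_n=2^{-n}$. Fix $n_0$ so that the closed $\delta_{n_0}$-neighbourhood $K'$ of $K$ lies in $\inte R$. Consider the $\delta_n$-clusters $Q$ for $n_0\leq n\leq n_1$, treating different levels as distinct. For each, choose $x_Q\in Q$ and a smooth cutoff $\chi_Q$. We take it equal to one on the $\delta_n/4$-neighbourhood of $Q$ and supported in the $\delta_n/3$-neighbourhood, with $|D^i\chi_Q|\lesssim\delta_n^{-i}$. Its support lies in a ball $B_Q$ of radius $O(\delta_n)$ about $x_Q$. Take $n_1$ so large that $F$ is defined, with $|D^2F|\leq2\eta$, on the balls of level $n_1$.

At levels $n<n_1$, let $T_Q$ be affine with differential $dF(x_Q)$. At level $n_1$, let $T_Q$ be $F$ plus a constant. Fix the constants recursively by $T_Q(x_Q)=T_{Q'}(x_Q)$, where $Q'$ is the parent of $Q$ and $T_{Q'}=0$ at level $n_0$. The bound on $\|dF\|_K$ gives
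\begin{equation}\label{e:TQ}
|D^i(T_Q-T_{Q'})|\lesssim\eta\,\delta_n^{2-i}\quad\text{on }B_Q,\qquad i=0,1,2 .
\end{equation}
Set $f=\sum_Q\chi_Q(T_Q-T_{Q'})$, summing over all levels. Cutoffs of the same level have disjoint supports, and $\chi_{Q'}=1$ near the support of $\chi_Q$. The sum therefore telescopes: near any point of its support, $f=T_{Q'}+\chi_Q(T_Q-T_{Q'})$ for a single $Q$. Since $T_{Q'}$ is affine, \eqref{e:TQ} gives $|D^2f|\lesssim\eta$, and hence $\|f\|_{C^2}\lesssim\eta$. Near $K$, the function $f$ equals some $T_Q$ of level $n_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Take $K$ from Lemma~\ref{lem:K}; it is totally disconnected by (b). Take $v$ from Lemma~\ref{lem:cohom} and apply Lemma~\ref{lem:ext} to $F=\tau-v\circ P+v$. The constants depend on $K$ but not on $\eta$, so $\|f\|_{C^2}$ is as small as we wish.
\end{proof}

\section{Limits on slow mixing}\label{sec:pos}

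We prove Theorem~\ref{thm:positive}. Let $X\in\A^r$ be topologically mixing, with $r>2$.

\subsection{Separation at every scale}
The integral of $\alpha$ around a rectangle is, up to sign, the temporal distance: the time by which the lift of its sides to strong leaves fails to close. Put
$$
\kappa(w)=\max\Big\{\Big|\oint_{\partial Q}\alpha\Big|:\ Q\subset R_w\text{ a rectangle}\Big\}.
$$

\begin{lemma}[Separation]\label{lem:sep}
We have $\kappa(w)\asymp|R_w|(1+|G(w)|)$. Hence there are $C_1>1$ and $\theta\in(0,1)$ such that, if $w'$ is obtained by adding $j$ symbols at the ends of $w$, then
\begin{equation}\label{e:sep}
C_1^{-j}\kappa(w)\leq\kappa(w')\leq C_1\theta^j\kappa(w).
\end{equation}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:curv} gives the upper bound, and also the lower bound when $|G(w)|$ exceeds a constant $C$. Suppose that $G$ is unbounded. A word with $|G(w)|\leq C$ then has a right extension $w'$, by boundedly many symbols, with $|G(w')|>C$. So $\kappa(w)\geq\kappa(w')\gtrsim|R_w|$.

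Suppose that $G$ is bounded. The quantity $\nu(w)=\oint_{\partial R_w}\alpha$ is additive under right extensions, and by \eqref{e:alpha} under left extensions. It is $O(|R_w|)$. It thus defines a shift-invariant signed measure with bounded density with respect to area. By ergodicity, $\nu(w)=c|R_w|$, and we are done if $c\neq0$.

If $c=0$, then additivity, invariance and continuity show that $\alpha$ integrates to zero around every rectangle in $R$. Any small transverse rectangle can be cut into finitely many that flow into $R$. So all temporal distances vanish, and the strong foliations are jointly integrable. In dimension three this contradicts mixing, by Plante's theorem \cite{Pl}, see also \cite[\S2]{TZ}.

Finally, \eqref{e:sep} follows from \eqref{e:dist} and $|G(w')-G(w)|\lesssim j$.
\end{proof}

\subsection{Twisted transfer operators}
We use the standard reduction to the one-sided shift $(\Sigma^+,\sigma)$, see \cite{PP}. After adding a H\"older coboundary, $\tau$ depends only on the future. The equilibrium state is the suspension of a Gibbs measure $\mu$, with normalised transfer operator $\LL h(x)=\sum_ap(ax)h(ax)$. Increase $\theta$ so that $p$ and $\tau$ are Lipschitz for the usual metric $d_\theta$, and let $|\cdot|_\theta$ be the Lipschitz seminorm. Put
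$$
\LL_sh=\LL(e^{s\tau}h),\qquad\|h\|_b=\max\big(\|h\|_\infty,|h|_\theta/|b|\big).
$$
For a mixing flow, the following estimate implies exponential mixing, by the Laplace transform argument of \cite{Po,Do}, see also \cite[\S3]{TZ}. It therefore proves Theorem~\ref{thm:positive}.

\begin{theorem}[Dolgopyat estimate]\label{thm:dolgo}
There are $C,c>0$ such that $\|\LL_{a+ib}^n\|_b\leq|b|^Ce^{-cn}$ for all $n\geq0$, $|a|\leq c$ and $|b|\geq C$.
\end{theorem}

We follow Dolgopyat's method of majorants, at a scale that depends on the point as in \cite{TZ}. We may assume $b>0$. For $x,x'$ in a cylinder $[w]$ and an admissible past $y=\dots y_{-2}y_{-1}$, let
$$
\Delta_y(x,x')=\sum_{j\geq1}\big(\tau(y_{-j}\dots y_{-1}x)-\tau(y_{-j}\dots y_{-1}x')\big).
$$
Iterate \eqref{e:alpha} forwards on the stable sides of a rectangle and backwards on its unstable sides. This expresses $\oint\alpha$ as the alternating sum of $\tau$ over the full orbits of the four corners. That sum is unchanged by H\"older coboundaries, so
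\begin{equation}\label{e:kappa}
\kappa(w)=\max_{y,y'}\ \max_{x,x'\in[w]}|\Delta_y(x,x')-\Delta_{y'}(x,x')| .
\end{equation}

Let $\epsilon(w)=b\kappa(w)+\theta^{|w|}$. Given a constant $B$, call a pair $(h,H)$ \emph{controlled} if $H>0$, $|h|\leq H$, and
\begin{equation}\label{e:cone}
|h(x)-e^{ib\Delta_y(x,x')}h(x')|\leq B\epsilon(w)H(x')
\end{equation}
for all words $w$, all $x,x'\in[w]$ and all pasts $y$. Call $w$ a \emph{cell} if $b\kappa(w)\leq1$ and no proper prefix has this property. For large $b$ the cells partition $\Sigma^+$ and satisfy $b\kappa(w)\geq1/C_1$. Their lengths tend to infinity with $b$.

\begin{lemma}[Cancellation]\label{lem:cancel}
There are $B$, $m$ and $\eta\in(0,\frac12]$ such that the following hold for large $b$.
\begin{itemize}
\item[(1)] If $\|h\|_b\leq1$ and $b\theta^n\leq1$, then $(\LL_{ib}^nh,1)$ is controlled.
\item[(2)] If $(h,H)$ is controlled, then so is $(\LL_{ib}^mh,\LL^m(\chi H))$ for some $\chi$ of the following form. For each cell $w$, it equals $1-\eta$ on one cylinder $[uwv]$, where $u$ and $v$ have $m$ symbols. Elsewhere it equals $1$.
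\end{itemize}
\end{lemma}

\begin{proof}
Write $\LL_{ib}^mh(x)=\sum_uZ_u(x)$, where $Z_u(x)=p_m(ux)e^{ibS_m\tau(ux)}h(ux)$ and $p_m=\prod_{j<m}p\circ\sigma^j$. For a past $z$ of $u$ we have
\begin{equation}\label{e:phase}
S_m\tau(ux)+\Delta_z(ux,ux')=S_m\tau(ux')+\Delta_{zu}(x,x').
\end{equation}
To compare the sums at $x,x'\in[w]$, apply \eqref{e:cone} on $[uw]$, where $\epsilon(uw)\leq C_1\theta^m\epsilon(w)$. Then use \eqref{e:phase}, replace $\Delta_{zu}$ by $\Delta_y$ using \eqref{e:kappa}, and use $p_m(ux)/p_m(ux')=1+O(\theta^{|w|})$. This gives
$$
|\LL_{ib}^mh(x)-e^{ib\Delta_y(x,x')}\LL_{ib}^mh(x')|\leq C(1+B\theta^m)\,\epsilon(w)\,\LL^mH(x'),
$$
with $C$ independent of $B$ and $m$. Since $\chi\geq\frac12$, condition \eqref{e:cone} is preserved if $B\geq4C$ and $B\theta^m\leq1$. For (1), repeat the computation with $n$ in place of $m$. In place of \eqref{e:cone}, use that its left side on $[uw]$ is $O(b\theta^{n+|w|})=O(\theta^{|w|})$. Enlarge $B$ if necessary.

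It remains to choose $\chi$ so that $|\LL_{ib}^mh|\leq\LL^m(\chi H)$ on a given cell $[w]$. Take $y,y',x_1,x_2$ attaining the maximum in \eqref{e:kappa}, and let $u,u'$ be the last $m$ symbols of $y,y'$. They are different for large $m$, as otherwise $\kappa(w)\leq\kappa(uw)$. If $|h|\leq H/2$ on all of $[uw]$, or on all of $[u'w]$, we use that branch and any $v$.

Otherwise both cylinders contain a point where $|h|>H/2$. Apply \eqref{e:cone} with that point as $x'$. We find that $h$ does not vanish on these cylinders and that, by \eqref{e:phase}, the ratio $q=Z_u/Z_{u'}$ satisfies
$$
q(x)/q(x')=e^{ib(\Delta_y-\Delta_{y'})(x,x')}\big(1+O(B\theta^m+\theta^{|w|})\big),\qquad x,x'\in[w].
$$
For the pair $x_1,x_2$, the phase has modulus between $1/C_1$ and $1$. So for large $m$ and $b$, we have $|\arg q|\geq1/(3C_1)$ at one of these points. Let $[wv]$ contain that point. Since $b\kappa(wv)\leq C_1\theta^m$, we have $|\arg q|\geq1/(4C_1)$ on $[wv]$. Also $|q|$ is almost constant, so after possibly exchanging $u$ and $u'$ we have $|Z_u|\leq2|Z_{u'}|$ there. Hence $|Z_u+Z_{u'}|\leq(1-\eta)|Z_u|+|Z_{u'}|$ on $[wv]$, with $\eta$ depending only on $C_1$.
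\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dolgo}]
Let $\|h\|_b\leq1$ and let $n_0\asymp\ln b$ satisfy $b\theta^{n_0}\leq1$. Lemma~\ref{lem:cancel} gives
$$
|\LL_{ib}^{n_0+km}h|\leq H_k,\qquad H_0=1,\quad H_k=\LL^m(\chi_kH_{k-1}).
$$
Let $E_k$ be the union of the cylinders $[wv]$ chosen at step $k$. By Cauchy--Schwarz,
$$
H_k^2\leq\LL^m(\chi_k^2)\,\LL^m(H_{k-1}^2)\leq(1-\eta'\mathbf 1_{E_k})\,\LL^m(H_{k-1}^2),
$$
with $\eta'>0$ independent of $b$. Therefore
\begin{equation}\label{e:prod}
\int H_k^2\,d\mu\leq\int\prod_{i=1}^k\big(1-\eta'\mathbf 1_{E_i}(\sigma^{im}x)\big)\,d\mu(x).
\end{equation}

Let $t_i(x)$ be the position of the last symbol of the cell that starts at position $im$. This is a stopping time. The event $\sigma^{im}x\in E_i$ prescribes the next $m$ symbols. By the Gibbs property, its conditional probability given the symbols up to $t_i$ is bounded below, independently of $b$.

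Fix $j$ with $C_1\theta^{jm}<C_1^{-m-1}$. Then $t_{i+j}\geq t_i+m$. Indeed, otherwise the word $w'$ running from $im$ to $\max(t_i,t_{i+j})$ would extend the first cell by at most $m$ symbols and the second by at least $jm$. By \eqref{e:sep} we would get $C_1^{-m-1}\leq b\kappa(w')\leq C_1\theta^{jm}$. So we may keep every $j$-th factor in \eqref{e:prod} and condition successively. This gives $\int H_k^2\,d\mu\lesssim e^{-ck}$, and hence $\|\LL_{ib}^nh\|_{L^2(\mu)}\leq b^Ce^{-cn}$ for all $n$.

We now use the Perron--Frobenius and Lasota--Yorke bounds \cite{PP},
$$
\|\LL_{ib}^nh\|_\infty\lesssim\|h\|_{L^1(\mu)}+e^{-cn}b\|h\|_b,\qquad|\LL_{ib}^nh|_\theta\lesssim b\|h\|_\infty+\theta^n|h|_\theta .
$$
Applying the $L^2$ bound and these two bounds to three consecutive blocks of iterates proves the theorem for $a=0$.

Finally, $s\mapsto\LL_s^n$ is holomorphic. On the disc $|s-ib|\leq a_0$ its norm is $O(e^{Ca_0n})$, and on the vertical diameter it is $O(b^Ce^{-cn})$. Choose $a_0$ with $Ca_0\leq c/2$. For $|a|$ small compared with $a_0$, the diameter has harmonic measure at least $\frac12$ in the half-disc containing $a+ib$. The two-constants theorem then gives $\|\LL_{a+ib}^n\|_b\lesssim b^Ce^{-cn/4}$.
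\end{proof}

\end{document}
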